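\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\pw}{\operatorname{pw}}
\newcommand{\pf}{\noindent{\it Proof:} }

\begin{document}

\title{Circle patterns with arbitrary intersection angles and the order of their convergence to holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Pairs of circle patterns with the same combinatorics and intersection angles are studied, with no restriction on the combinatorics, the angles or the ratios of neighbouring radii. Suppose that one pattern is embedded with radii at most $\e$, and that the other is immersed and bounded. It is shown that, in the interior, the discrete map and the quotient of radii differ from a holomorphic function and the modulus of its derivative by $O(\e^2\log(1/\e))$, with an absolute constant. It follows that Thurston's approximation of the Riemann map converges for all circle patterns. Its exponent of convergence is determined for every bounded simply connected domain. The error is always $O(\e^{1/2})$, and it is $O(\e)$ for smooth, convex and polygonal domains.
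\end{abstract}

\section{Introduction. Circle patterns and holomorphic maps}

Two circle patterns with the same combinatorics and intersection angles are regarded as a discrete holomorphic map, the quotient of corresponding radii playing the role of $|f'|$. How faithful this picture is has been a basic question since Thurston \cite{T} proposed to compute the Riemann map with circle packings.

For hexagonal packings the convergence of Thurston's scheme was proved by Rodin and Sullivan \cite{RS}. Error estimates were given by Rodin \cite{R} and He \cite{He1}, and $C^\infty$-convergence by He and Schramm \cite{HS2}. For packings with arbitrary combinatorics He and Schramm \cite{HS1} proved convergence, without a rate. Less is known when the circles overlap. Schramm \cite{S} treated orthogonal patterns on the square grid, and B\"ucking \cite{Bu1} isoradial patterns with uniformly bounded angles. For general combinatorics B\"ucking \cite{Bu2} proved convergence, again without a rate, when the kites of both patterns are convex and the quotients of their diagonals are uniformly bounded. In the linear theory such assumptions were removed in \cite{GJN}, and polynomial rates were obtained in \cite{P}.

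A second line of work constructs analogs of particular functions by the methods of integrable systems \cite{S},\cite{BH},\cite{BMS},\cite{AB}. As Agafonov and Bobenko \cite{AB} found for the hexagonal $z^c$, most solutions of the discrete equations behave irregularly, and the one that mimics the smooth function is distinguished by being an immersion. One may ask whether immersedness alone forces a pattern to be close to a holomorphic function, and how close.

In this paper we answer this question for all combinatorics and all angles. By a {\it quad-graph} we mean a finite regular cell decomposition of a closed disc into quadrilaterals, with vertices coloured alternately white and black, and with all interior vertices of degree at least three.

\begin{definition}
A circle pattern $P$ assigns a point $z_y\in{\mathbb C}$ to each vertex $y$ of a quad-graph, so that each face $e=(v,b,w,b')$, with $v,w$ white, becomes a positively oriented kite symmetric in the line through $z_v,z_w$. The kite need not be convex. Its angle $\theta_e\in(0,\pi)$ at the black vertices is the intersection angle.
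\end{definition}
The black neighbours of a white vertex $v$ lie on a circle with centre $z_v$ and radius $r_v$. The largest radius is the {\it mesh} of $P$.

\begin{definition}
A pattern is an immersion if the angles of its kites add up to $2\pi$ at each interior vertex. It is embedded if its kites form a cell decomposition of a closed Jordan domain, the carrier. Two patterns are equivalent if they have the same quad-graph and the same intersection angles.
\end{definition}
This covers the hexagonal, square grid and quasi-regular patterns of \cite{AB}, and the circumcircles of Delaunay triangulations. A circle packing becomes a pattern with $\theta=\pi/2$ when the circles through the triples of touching points are added.

We write $B(x,s)$ for an open disc and $B_s=B(0,s)$. A vertex $y$ is said to lie in a set if $z_y$ does. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $P$ be an embedded pattern of mesh at most $\e\le1/2$ whose carrier contains $B_1$. Let $\tilde P$ be an equivalent immersion with $|\tilde z|\le1$ at all vertices. Then there is a holomorphic function $f$ on $B_{2/3}$ with $|f|\le C$ such that
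\begin{equation}\label{mainest}
|\tilde z_y-f(z_y)|\le C\e^2\log\frac1\e,\qquad
\Big|\frac{\tilde r_v}{r_v}-|f'(z_v)|\Big|\le C\e^2\log\frac1\e
\end{equation}
for all vertices $y$ and all white vertices $v$ in $B_{1/2}$.
\end{theorem}
Thus circle patterns are accurate to second order, up to a logarithm, even when they have no symmetry and their kites degenerate. The exponent $2$ is best possible.

Call an immersion {\it maximal} if its boundary circles touch the unit circle from inside and its other circles lie in $B_1$. Every immersion is equivalent to a maximal one (Proposition \ref{maximal}). Let $\Omega$ be a bounded simply connected domain, $d$ the distance to $\partial\Omega$, and $\Phi:\Omega\to B_1$ a conformal map with $\Phi(x_0)=0$. An {\it $\e$-filling} of $\Omega$ is an embedded pattern of mesh at most $\e$ such that the interior of its carrier lies in $\Omega$ and contains $x_0$, and $d\le\e$ on the boundary of the carrier. Put
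$$
\mu=\min\{1,(\e/d)^{3/2}\},\qquad {\cal E}(\e)=\int_\Omega\mu\,|\Phi'|^2 .
$$
All double integrals are taken with respect to area.

\begin{theorem}\label{riemann}
For each $\tau\in(0,1)$ there are constants $c_\tau,C_\tau>0$, depending only on $\tau$, with the following property. Every $\e$-filling $P$ with $\e\le c_\tau d(x_0)$ is equivalent to a maximal pattern $\tilde P$ such that
\begin{equation}\label{riemest}
|\tilde z_y-\Phi(z_y)|\le C_\tau{\cal E}(\e),\qquad
\Big|\log\frac{\tilde r_v}{r_v|\Phi'(z_v)|}\Big|\le C_\tau{\cal E}(\e)
\end{equation}
at all vertices in $\{|\Phi|\le\tau\}$.
\end{theorem}

\begin{corollary}\label{rates}
Let ${\cal A}(t)$ be the area of $\Phi(\{d<t\})$.
\begin{itemize}
\item For every domain ${\cal E}(\e)\le C(\e/d(x_0))^{1/2}$, with an absolute constant.
\item For $0<\gamma\le1$, the errors in (\ref{riemest}) can be made $O(\e^\gamma)$ for all $\e$-fillings if and only if ${\cal A}(t)=O(t^\gamma)$.
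\item If $\Omega$ is convex, a Jordan polygon, or of class $C^{1,\alpha}$, the errors are $O(\e)$, and this order is attained.
\end{itemize}
\end{corollary}
I am not aware of an earlier proof of the order $\e$, even for hexagonal packings.

In section \ref{secEuc} the equations for the radii are written as Cauchy--Riemann equations with an error that depends only on the mesh. Section \ref{secHyp} contains the Schwarz lemma and a linear inequality for the hyperbolic radii. Theorem \ref{main} is proved in section \ref{secMain}. The crucial point is that the first order error cancels after summation by parts over the inscribed polygons. Theorem \ref{riemann} is proved in section \ref{secRiem}, and Corollary \ref{rates} in section \ref{secGen}. The analytic tools are adapted from elliptic regularity theory, in particular Moser's logarithmic estimate \cite{M} and regularity above the microscopic scale as in \cite{AL}. Estimating sums over diagonals by areas of quadrilaterals, and testing against smooth functions, are used in the linear theory in \cite{GJN},\cite{P}.

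\section{Euclidean description of circle patterns}\label{secEuc}

Unless stated otherwise, $P$ is embedded of mesh at most $\e$, $\tilde P$ is an equivalent immersion, and a tilde marks the quantities of $\tilde P$. The letters $c,C$ denote positive constants which may change from line to line.

For a face $e=(v,b,w,b')$ write $z_w-z_v=Ln$ and $z_{b'}-z_b=2ihn$ with $|n|=1$ and $L,h>0$. We call $[z_v,z_w]$ the {\it axis} and $[z_b,z_{b'}]$ the {\it chord}. The kite has area $A=hL$. Let $\phi_v,\phi_w$ be its half-angles at $v,w$, and $a_v=r_v\cos\phi_v=h\cot\phi_v$. Then
\begin{equation}\label{kite}
\phi_v+\phi_w+\theta=\pi,\qquad \frac{r_v}{r_w}=\cos\theta+\sin\theta\cot\phi_v,\qquad L=a_v+a_w .
\end{equation}
If $x_e$ is the midpoint of the axis, the midpoint of the chord is $x_e-\sigma n$, where
$$
\sigma=\frac{a_w-a_v}2=\frac{r_w^2-r_v^2}{2L},\qquad|\sigma|\le\e .
$$
Put $\nabla\chi=(\chi_w-\chi_v)/L$ for a function on white vertices, and $\nabla\chi=(\chi_{b'}-\chi_b)/(2h)$ for a function on black ones. The symbol $\sum_B$ denotes the sum over the faces whose convex hull meets $B$. Since $P$ is embedded, $\sum_{B(x,s)}A\le\pi(s+2\e)^2$.

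The {\it cell} $\Pi_v$ of an interior white vertex is the convex polygon spanned by its black neighbours. The cell $\Pi_b$ of an interior black vertex is the union of the triangles $(z_b,z_v,z_w)$ around it. A kite is the algebraic sum of the oriented triangles $(z_v,z_b,z_{b'})$ and $(z_w,z_{b'},z_b)$, and those at $v$ add up to $\Pi_v$. Hence the cells of either colour tile the part of the carrier at distance more than $\e$ from its boundary. There we regard functions on vertices as step functions.

Given a centre $x$, let $\var_t\chi$ be the sum of the absolute jumps of $\chi$ over all crossings of the circle $|z-x|=t$ with chords (with axes, for a function on black vertices). A segment of length $l$ has at most $l$ crossings when these are integrated over $t$. Therefore
\begin{equation}\label{coarea}
\int_{t_1}^{t_2}\var_t\chi\,dt\le2\sum_{\{t_1\le|z-x|\le t_2\}}A|\nabla\chi| .
\end{equation}
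Each point of $\Pi_b$ is a convex combination of the white neighbours of $b$. So in the tiled region a smooth function $D$ satisfies
\begin{equation}\label{interp}
|D(x)|\le\max_{|z_v-x|\le2\e}|D(z_v)|+C\e^2\max_{|z-x|\le2\e}|\nabla^2D| .
\end{equation}

Put $V=\tilde r/r$, $u=\log V$ and $\psi=\tilde\phi_v-\phi_v=\phi_w-\tilde\phi_w$. The angles $\psi$ add up to zero around an interior white vertex, and all edges at a black vertex are rotated by the same angle. Hence there is a real function $\omega$ on black vertices with
\begin{equation}\label{hirota}
\tilde z_b-\tilde z_v=e^{u_v+i\omega_b}(z_b-z_v),\qquad\omega_{b'}-\omega_b=2\psi
\end{equation}
(this is the Hirota form of the equations, see \cite{BMS}). Put $g=\nabla u$ and $p=\nabla\omega=\psi/h$. If $\chi$ vanishes at the boundary white vertices, then
\begin{equation}\label{div}
\sum A\,p\,\nabla\chi=0 .
\end{equation}

\begin{lemma}\label{CR}
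For a fixed kite of $P$, $p$ is an increasing function of $g$ which vanishes at $g=0$, and
\begin{equation}\label{cr}
|g-p|\le4\e\,pg,\qquad|g-p-\sigma pg|\le2\e^2pg\,(|p|+|g|).
\end{equation}
\end{lemma}
\pf Monotonicity follows from (\ref{kite}). Reversing $e$ if necessary, let $\delta=u_w-u_v>0$. The sine rule gives $e^\delta=(\cot\psi+\cot\phi_v)/(\cot\psi-\cot\phi_w)$, that is, $h\cot\psi=\sigma+\frac L2\coth\frac\delta2$. Thus
$$
\frac1p-\frac1g-\sigma=\Big(\frac h\psi-h\cot\psi\Big)+\Big(\frac L2\coth\frac\delta2-\frac L\delta\Big).
$$
The second bracket lies between $0$ and $\e\min\{1,\e g\}$. The first lies between $0$ and $2\e\min\{1,\psi\}\le2\e\min\{1,\e p\}$. This is clear for $\psi\le\pi/2$. For $\psi>\pi/2$ note that $\psi<\phi_w$ gives $-h\cot\psi<-a_w\le\e$. Multiply by $pg$. Q.E.D.

\medskip

In particular, $|p|\ge|g|/(1+4\e|g|)$, and $|p|\le2|g|$ if $8\e|g|\le1$.

Since $p$ and $g$ have the same sign, $u$ and $\omega$ obey the {\it maximum principle} (cf. \cite{He2}): at an interior vertex either all neighbouring values equal the value there, or there are both larger and smaller ones. This holds for any two equivalent immersions. So the values in a disc lie between the values on the cells meeting its boundary circle.

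A M\"obius map $T$ whose pole lies outside the discs takes an immersion, or a part of one, to an equivalent immersion. For $T(z)=1/(z-a)$ the radius $r_v$ is divided by $\pw_v(a)=|z_v-a|^2-r_v^2$. In general, away from the pole, the pair $P,T(P)$ has
\begin{equation}\label{mobius}
u_v=\log|T'(z_v)|+O(r_v^2),\qquad\omega_b=\arg T'(z_b),\qquad\tilde z_v=T(z_v)+O(r_v^2).
\end{equation}

\begin{lemma}\label{lip}
Let $s\ge8\e$, let $B(x,3s)$ lie in the carrier, and let $V\le\Lambda$ in $B(x,3s)$. Then the $\tilde z$-images of the vertices in $B(x,s)$ form a set of diameter at most $C\Lambda s$.
\end{lemma}
\pf Take a simple path of white vertices in $B(x,5s/2)$. In $\sum\tilde L=\sum(\tilde r_v\cos\tilde\phi_v+\tilde r_w\cos\tilde\phi_w)$ the radius at an inner vertex of the path has a positive coefficient, because the two half-angles there add up to less than $\pi$. So we may replace $\tilde r$ by $\Lambda r$, at a cost of at most $\Lambda\e$ at each end. Since $r_v\cos\tilde\phi_v+r_w\cos\tilde\phi_w=L\cos\psi$, we get $\sum\tilde L\le\Lambda(\sum L+2\e)$.

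By the averaging used for (\ref{coarea}), there is a generic $t\in(s+2\e,2s)$ such that $\sum L\le Cs$ over the chords crossing the circle $|z-x|=t$. The centres $\tilde z_v$ of the cells meeting this circle therefore form a set of diameter at most $C\Lambda s$. The centres of the cells inside it lie in the convex hull of this set, because $\sum_{e\ni v}(\tilde h/\tilde L)(\tilde z_w-\tilde z_v)=\sum_{e\ni v}\tilde h\tilde n=0$. A black vertex is within $\Lambda\e$ of a neighbouring centre. Q.E.D.

\begin{lemma}\label{harnack}
Let $B_1$ lie in the carrier and let $u$ have constant sign in $B_1$. Let $M\ge1$ and $M\e\le c$. If $|u|\le M$ at one white vertex of $B_{3/4}$, then $|u|\le CM$ at all of them.
\end{lemma}
\pf Put $Y=1+|u|/M$, and multiply $g,p$ by $\pm1/M$ so that $g=\nabla Y$. The first inequality (\ref{cr}) then holds with $M\e$ in place of $\e$. Suppose $Y\ge N>2$ somewhere in $B_{3/4}$, where $NM\e$ is small, and let $\bar Y=\min\{Y,N\}$. The maximum principle and (\ref{coarea}) give
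\begin{equation}\label{logN}
\log(N/2)\le C\sum_{B_{0.85}}A|\nabla\log\bar Y| .
\end{equation}
Let $\eta$ be a Lipschitz cut-off equal to $1$ on $B_{0.9}$ and to $0$ outside $B_{0.95}$. Use (\ref{div}) with $\chi=(\eta^2/Y-1/N)_+$, orienting each face so that $p\ge0$.

If $\chi_w>\chi_v$, then $\eta_w^2/Y_w$ exceeds both $1/N$ and $\eta_v^2/Y_v$. Hence $g\le CY_w/\eta_w\le CN$, so $p\le2g$. Also $\nabla\chi\le C\eta_w/Y_w$. Thus $p\nabla\chi\le C$ on every face, and (\ref{div}) gives $\sum_{B_{0.85}}Ap|\nabla(1/\bar Y)|\le C$.

Finally $p\ge\min\{g/2,N\}$. With $q=\bar Y_w/\bar Y_v$ this yields
$$
p|\nabla(1/\bar Y)|\ge\min\Big\{\frac{(q-1)^2}{2qL^2},\frac{q-1}L\Big\}\ge\min\Big\{\frac12|\nabla\log\bar Y|^2,|\nabla\log\bar Y|\Big\}.
$$
So the right side of (\ref{logN}) is bounded independently of $N$. This is a contradiction if $N$ is a large absolute constant and $c$ is small. Q.E.D.

\section{Hyperbolic description. Schwarz lemma and maximal patterns}\label{secHyp}

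We need an inequality for angles. If $\alpha_j,\beta_j\in(0,\pi)$, $1\le j\le l$, $l\ge3$, and $\sum\alpha_j=\sum\beta_j=\pi$, then
\begin{equation}\label{cot}
\sum\sin^2\beta_j\cot\alpha_j\ge\sum\sin\beta_j\cos\beta_j>0 .
\end{equation}
Indeed, inscribe in the unit circle the polygons with central angles $2\alpha_j$ and $2\beta_j$. Triangulate both by the diagonals from the first vertex, and map the first onto the second piecewise affinely. By the cotangent formula the Dirichlet energy $\frac12\int|\nabla\cdot|^2$ of this map is the left side, since the two angles opposite a diagonal add up to $\pi$. The energy is at least the area of the image, which is the right side.

The geodesic curvature of a circle in the Poincar\'e metric of $B_1$ is
$$
k_v=\frac{1-|z_v|^2+r_v^2}{2r_v}.
$$
It is defined for all oriented circles and is invariant under automorphisms of $B_1$. If $r_v<1$, then $k_v>1$ means that the circle lies in $B_1$, and $k_v=1$ that it is a horocycle. For an interior vertex with $k_v>1$, move the circle so that its centre is $0$, and let $\alpha_e$ be the half-angles at $v$ in this position. They add up to $\pi$. Now $\sqrt{k_v^2-1}=(1-r_v^2)/(2r_v)$ and $|z_w|^2=r_v^2+r_w^2-2r_vr_w\cos\theta$, where $r_w$ is signed if a disc has been turned inside out. With (\ref{kite}) this gives
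\begin{equation}\label{hyp}
\frac{k_w}{k_v}=\cos\theta+q_v\sin\theta\cot\alpha_e,\qquad q_v=\sqrt{1-k_v^{-2}} .
\end{equation}
The next two statements are variants of known results, see \cite{BSt} for packings and \cite{BSp},\cite{Bu2} for patterns.

\begin{lemma}\label{schwarz}
Let $P,\tilde P$ be equivalent immersions with radii less than $1$. Suppose that $\tilde k\ge1$, with strict inequality at interior vertices. If $k\le\tilde k$ at the boundary white vertices, then $k\le\tilde k$ everywhere.
\end{lemma}
\pf Otherwise $k/\tilde k$ has a maximum greater than $1$ at an interior vertex $v$. There $q_v>\tilde q_v$, and $q_v\cot\alpha_e\le\tilde q_v\cot\tilde\alpha_e$ by (\ref{hyp}). Multiply by $\sin^2\tilde\alpha_e$ and sum. By (\ref{cot}) we get $q_v\le\tilde q_v$, a contradiction. Q.E.D.

\begin{proposition}\label{maximal}
Every immersion is equivalent to a maximal one, which is unique up to automorphisms of $B_1$.
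\end{proposition}
\pf For $k_v>1$ and $k_w\ge1$, the angle $\alpha_e$ defined by (\ref{hyp}) increases with $k_v$ and decreases with $k_w$. It tends to $0$ as $k_v\to1$, uniformly in $k_w$. Consider the functions $k\ge1$ with $k_v>1$ and $\sum\alpha_e\ge\pi$ at interior vertices. A small copy of the given immersion provides one. The family is closed under minima, and its interior values stay away from $1$. So its infimum belongs to it. The infimum equals $1$ on the boundary and has all angle sums equal to $\pi$, since otherwise one of its values could be lowered.

Each face now determines a hyperbolic kite, possibly with ideal white vertices. These kites close up around all interior vertices. Developing them into $B_1$ gives the circles and intersection points of a maximal pattern. Uniqueness follows from Lemma \ref{schwarz}. Q.E.D.

\medskip

Let $P$ again be embedded, and let $\tilde P$ be as in Lemma \ref{schwarz}. Put
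\begin{equation}\label{kappa}
\kappa_v=r_v\tilde k_v=\frac{1-|\tilde z_v|^2+\tilde r_v^2}{2V_v}.
\end{equation}
This discrete analog of $(1-|f|^2)/(2|f'|)$ is unchanged by automorphisms applied to $\tilde P$. If $B(x,R)$ lies in the carrier and $R>\e$, apply Lemma \ref{schwarz} to $(P-x)/R$. We obtain
\begin{equation}\label{lower}
\kappa_v\ge\frac{R^2-|z_v-x|^2}{2R}.
\end{equation}
Let $\Delta_P\chi(v)=\sum_{e\ni v}(h/L)(\chi_w-\chi_v)$ be the linear Laplacian of $P$, and let $|\Pi_v|$ denote area. Subharmonicity of quotients of radii was observed for packings by Dubejko \cite{D}. We need the following hyperbolic version.

\begin{lemma}\label{sub}
At interior vertices $\Delta_P\kappa\ge-|\Pi_v|/\kappa_v$, and $\Delta_P\pw(x)=2|\Pi_v|$ for every $x$.
\end{lemma}
\pf We have $h/L=r_v\sin^2\phi_v/(r_w\sin\theta)$. Hence (\ref{kite}) and (\ref{hyp}) give
$$
\frac hL(\kappa_w-\kappa_v)=\kappa_v\sin^2\phi_v\,(\tilde q_v\cot\tilde\alpha_e-\cot\phi_v).
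$$
By (\ref{cot}) the sum is at least $\kappa_v(\tilde q_v-1)|\Pi_v|/r_v^2$, and $1-\tilde q_v\le\tilde k_v^{-2}$. The second formula follows from $\nabla\pw(x)=2\re(\bar n(z_b-x))$. Q.E.D.

\section{Proof of the main theorem. Cauchy--Riemann equations to second order}\label{secMain}

We first treat the case of bounded $u$.

\begin{proposition}\label{local}
Let $B_1$ lie in the carrier, $|u|\le M$ in $B_1$ and $\e\le c$. Then there is a holomorphic function $f$ on $B_{0.7}$ with $C^{-1}\le|f'|\le C$ such that (\ref{mainest}) holds in $B_{1/2}$. Here $c$ and $C$ depend only on $M$.
\end{proposition}

Until this is proved, constants may depend on $M$. We work in a disc $B(x,2t)\subset B_1$ with a holomorphic function $H$ which is bounded there, together with its first three derivatives. Constants may depend on this bound too. Put
$$
\hat u_v=u_v-\re H(z_v),\quad\hat\omega_b=\omega_b-\im H(z_b),\quad\hat g=\nabla\hat u,\quad\hat p=\nabla\hat\omega .
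$$
Let $W_H$ be the step function $\hat u+i\hat\omega$, and $m(t)=\max_{B(x,2t)}|\hat u|\le C$. With derivatives taken at $x_e$, Taylor's formula gives
$$
g-\hat g=\re(H'n)+O(\e^2),\qquad p-\hat p=\re(H'n)-\sigma\re(H''n^2)+O(\e^2).
$$
Consequently
\begin{gather}
\hat g-\hat p=\sigma\big[(\re H'n)^2-\re(H''n^2)\big]+O(\e^2+\e|\hat g|+\e|\hat p\hat g|),\label{expand}\\
|\hat g-\hat p|\le C\e(1+|\hat p\hat g|).\label{rough}
\end{gather}
Indeed, if $|\hat g|$ is below a large constant, then $g-p=\sigma g^2+O(\e^2)$ by (\ref{cr}). Otherwise $1\le pg\le4\hat p\hat g$, and all terms are $O(\e\hat p\hat g)$ by the first inequality (\ref{cr}).

\begin{lemma}\label{energy}
There is a constant $K_0$ such that for $t\ge K_0\e$ and $\gamma=m(t)/t+\e$,
$$
\sum_{B(x,t)}A|\hat p\hat g|\le Ct^2\gamma^2,\qquad\sum_{B(x,t)}A|\hat g|\le Ct^2\gamma .
$$
\end{lemma}
\pf Let $\lambda=C_1\gamma$ with $C_1\ge8$ large, and take $K_0\ge8$ so large that $\e\lambda$ is small. If $|\hat g|\le\lambda$, then $|\hat p-\hat g|\le C\e+8\e g^2\le\lambda/2$. By the monotonicity in Lemma \ref{CR}, if $|\hat g|>\lambda$ then $\hat p$ has the sign of $\hat g$ and $|\hat p|\ge\lambda/2$.

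Let $\zeta$ equal $-m(t)$ on $B(x,5t/4)$ and $m(t)$ outside $B(x,7t/4)$, with Lipschitz constant at most $\lambda/2$. Put $\chi=(\hat u-\zeta)_+$ in $B(x,2t)$ and $\chi=0$ elsewhere. Then $\nabla\chi=\nu_e(\hat g-\nabla\zeta)$, where $0\le\nu_e\le1$, $\nu_e=1$ on the faces meeting $B(x,t)$, and $\nu_e=0$ on those not meeting $B(x,2t)$. As in (\ref{div}), $\sum A\hat p\nabla\chi=0$.

A face with $|\hat g|\le\lambda$ contributes at least $-\frac94\nu_eA\lambda^2$ to this sum. Any other face contributes at least $\frac12\nu_eA\hat p\hat g$. This gives the first estimate. The second follows from $|\hat g|\le\lambda+2|\hat p\hat g|/\lambda$. Q.E.D.

\begin{lemma}\label{oscil}
If $K_0\e\le s\le R/2$ and $R\le c$, then
$$
\osc_{B(x,s)}W_H\le\frac{Cm(R)}{\sqrt{\log(R/s)}}+CR^2 .
$$
\end{lemma}
\pf By (\ref{rough}), $|\hat g|+|\hat p|\le C(|\hat p\hat g|^{1/2}+\e|\hat p\hat g|+\e)$. Put $E=\sum_{B(x,R)}A|\hat p\hat g|$, so that $E\le C(m(R)+\e R)^2\le C$. From (\ref{coarea}) on dyadic annuli and the Cauchy--Schwarz inequality we get
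$$
\int_s^R(\var_t\hat u+\var_t\hat\omega)\frac{dt}t\le C\Big(\sqrt{E\log(R/s)}+\frac{\e E}s+\e R\Big).
$$
So on one of these circles the oscillation of $W_H$ has the asserted bound. Take a M\"obius map $T$ with $\log T'=H+O(|z-x|^2)$. By (\ref{mobius}), on $B(x,2R)$ the functions $\hat u,\hat\omega$ differ by $O(R^2)$ from the functions $u,\omega$ of the pair $T(P),\tilde P$. The latter obey the maximum principle. Q.E.D.

\medskip

The next lemma contains the cancellation mentioned in the introduction.

\begin{lemma}\label{weak}
Let $t\ge K_0\e$, and let $\eta$ be smooth and supported in $B(x,t)$, with $|\eta|\le1/t$ and $|\nabla\eta|\le1/t^2$. Then
$$
\Big|\int W_H\,\bar\partial\eta\Big|\le C\Big(\frac{\e\,m(t)}t+\e^2\Big).
$$
\end{lemma}
\pf We first show that a smooth function $\Theta$ supported in $B(x,t)$ satisfies
\begin{equation}\label{cancel}
\Big|\sum A\sigma n^j\,\Theta(x_e)\Big|\le C\e^2t^2\max|\nabla\Theta|,\qquad j=-1,1,3 .
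\end{equation}
Let $Q_v(z)$ be either $r_v^2$ or $(z-z_v)^2$. It is holomorphic and $O(\e^2)$ on $\Pi_v$. By Green's formula
$$
\sum_e\int_{z_b}^{z_{b'}}(Q_v-Q_w)\Theta\,dz=2i\sum_v\int_{\Pi_v}Q_v\,\bar\partial\Theta=O(\e^2t^2\max|\nabla\Theta|).
$$
On the chord write $z=x_e+(iy-\sigma)n$ with $|y|\le h$. Then $Q_v-Q_w$ equals $-2L\sigma$ in the first case and $2Ln^2(iy-\sigma)$ in the second. Replacing $\Theta$ by $\Theta(x_e)$ changes the integral by $O(A\e^2\max|\nabla\Theta|)$, and turns it into $-4iA\sigma n\Theta(x_e)$ or $-4iA\sigma n^3\Theta(x_e)$ respectively. This proves (\ref{cancel}) for $j=1,3$. The case $j=-1$ follows by conjugation.

Let $\eta_e^*$ and $\eta_e$ be the means of $\eta$ over the chord and the axis. Since $\hat u$ jumps across chords and $\hat\omega$ across axes,
$$
-\int W_H\,\bar\partial\eta=\sum An(\hat g\eta_e^*-\hat p\eta_e)=\sum An\hat g(\eta_e^*-\eta_e)+\sum An(\hat g-\hat p)\eta_e .
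$$
The first sum on the right is $O(\e\gamma)$ by Lemma \ref{energy}. Insert (\ref{expand}) into the second. The remainder again contributes $O(\e\gamma)$, as $t\gamma\le C$. In the main term we replace $\eta_e$ by $\eta(x_e)$, at a cost $O(\e^2)$. The bracket in (\ref{expand}) is a combination of $1,n^2,n^{-2}$ with smooth coefficients. So the main term is $O(\e^2)$ by (\ref{cancel}). Q.E.D.

\medskip

By the {\it error of $H$} at a vertex we mean $|\hat u|$ or $|\hat\omega|$, according to the colour. Put $X_0=\e^2\log(1/\e)$.

\begin{lemma}\label{improve}
Let $R_0\in\{0.8,0.9\}$. Let $F$ be holomorphic on $B_{R_0}$, with $|F|\le C$ and with error at most $X\le C$ there. Then there is a holomorphic $G$ on $B_{R_0-0.1}$, with $|G|\le CX$, such that $F+G$ has error at most $C(\e X+X_0)$ in $B_{R_0-0.1}$.
\end{lemma}
\pf For a cut-off $\chi$ equal to $1$ near $x$ put
$$
{\cal C}_\chi W(x)=\frac1\pi\int\frac{W(z)\,\bar\partial\chi(z)}{x-z}.
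$$
This operator reproduces holomorphic functions. Take $\chi$ equal to $1$ on $B_{R_0-0.04}$ and supported in $B_{R_0-0.02}$, and set $G={\cal C}_\chi W_F$. On $B_{R_0-0.06}$ this function is holomorphic, and it is $O(X)$ together with its derivatives.

Let $Z$ be the maximum, over the vertices in $B_{R_0-0.08}$, of the error of $F+G$ multiplied by $R_0-0.08-|z|$. Let it be attained at the point $x$, and put $\delta=R_0-0.08-|x|$. Let $K\ge K_0$ be a large constant, chosen below. If $\delta\le8K^2\e$, then $Z\le CK^2\e X$. Suppose $\delta>8K^2\e$.

Put $H=F+\ell$, where $\ell$ is the Taylor polynomial of degree one of $G$ at $x$. Its error is $O(X)$ throughout $B_{R_0}$, and
$$
m(t)\le2Z/\delta+CXt^2\qquad\mbox{for }t\le\delta/4 .
$$
Moreover $W_H=W_F-\ell+O(\e X)$, so ${\cal C}_\chi W_H(x)=O(\e X)$.

Let $s=K\e$, and let $\vartheta$ be a radially decreasing cut-off of scale $s$, equal to $1$ on $B(x,s/2)$ and supported in $B(x,s)$. Then ${\cal C}_\vartheta W_H(x)$ is a weighted mean of $W_H$ over $B(x,s)$. It differs from ${\cal C}_\chi W_H(x)$ by the integral of $W_H$ against $\bar\partial[(\chi-\vartheta)/(\pi(x-z))]$. Split the function in brackets into pieces supported in the discs $B(x,2^js)$, and boundedly many outer pieces supported in discs of a small fixed radius. Lemma \ref{weak} applies to each piece, and summation gives
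$$
|{\cal C}_\vartheta W_H(x)|\le C\Big(\frac Z{K\delta}+\frac{\e X}\delta+X_0\Big).
$$
By Lemma \ref{oscil} with $R=K^2\e$, the oscillation of $W_H$ on $B(x,s)$ is at most $CZ/(\delta\sqrt{\log K})+CK^4\e^2$. At $x$ the functions $H$ and $F+G$ have the same error, namely $Z/\delta$. Therefore
$$
Z\le\frac{CZ}{\sqrt{\log K}}+CK^4(\e X+X_0),
$$
with $C$ independent of $K$. For large $K$ the first term is absorbed. Q.E.D.

\medskip

\noindent{\it Proof of Proposition \ref{local}:} Lemma \ref{oscil} with $H=0$ and fixed small $s,R$ bounds the oscillation of $\omega$ in $B_{0.9}$. After rotating $\tilde P$ we may assume that $\omega$ is bounded there. Apply Lemma \ref{improve} twice, starting from $F=0$. The first application gives error $O(\e)$. The second gives a bounded holomorphic $F$ on $B_{0.7}$ with error $O(X_0)$. Let $f$ be a primitive of $e^F$. The estimate for the radii is now proved, and it remains to locate the vertices.

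Take $H=F$ and put, in $B_{0.65}$,
$$
D_v=\tilde z_v-f(z_v)-\tfrac12r_v^2f'(z_v)\overline{F'(z_v)} .
$$
We claim that
\begin{equation}\label{gradD}
|\nabla D|\le C(X_0+\e|\hat g|).
\end{equation}
By (\ref{hirota}),
$$
\tilde z_w-\tilde z_v=e^{u_v+i\omega_b}(z_w-z_v)+e^{i\omega_b}(V_v-V_w)(z_b-z_w).
$$
Hence $|\nabla D|\le C\e(1+|g|)$, which suffices if $|\hat g|>1$. If $|\hat g|\le1$, then $\psi=O(\e)$, and we use the exact relations
$$
\tilde L\cos\psi=V_va_v+V_wa_w=L\Big(\frac{V_v+V_w}2+\sigma\nabla V\Big),\qquad\tilde n=n\,e^{i(\omega_b+\omega_{b'})/2}.
$$
With $f',F'$ taken at $x_e$, and up to relative errors $O(X_0+\e|\hat g|)$, they give
$$
\tilde L=L|f'|(1+\sigma\re F'n),\qquad\tilde n=n\frac{f'}{|f'|}(1-i\sigma\im F'n).
$$
So $\tilde L\tilde n=Lnf'+\frac12(r_w^2-r_v^2)f'\overline{F'}+O(L(X_0+\e|\hat g|))$, which proves (\ref{gradD}).

By Lemma \ref{energy} and (\ref{gradD}), the total variation of $D$ in $B(x,t)$ is at most $CX_0t^2$, for $x\in B_{0.55}$ and $K_0\e\le t\le0.02$. By the Poincar\'e inequality the means of $D$ over $B(x,t/2)$ and $B(x,t)$ differ by $O(X_0t)$. Put $s=K_0\e$. After adding a constant to $f$, the mean of $D$ over $B(x,s)$ is thus $O(X_0)$ for all $x\in B_{0.55}$.

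It remains to show that $\osc_{B(x,s)}D=O(X_0)$. By (\ref{coarea}) there is $t\in(s,2s)$ with $\var_tD=O(X_0)$. Let $P^*=T(P)$, where the M\"obius map $T$ agrees with $f$ to second order at $x$. In $B(x,3s)$ we have $D=\tilde z-z^*+O(\e^2)$ and $\log(\tilde r/r^*)=O(X_0)$. Translate $P^*$ and $\tilde P$ so that $z^*=O(\e)$ in this disc and $\tilde z-z^*=O(X_0)$ on the cells meeting the circle $|z-x|=t$. Then $\tilde z=O(\e)$ in the disc too, by Lemma \ref{lip}. Apply $1/(z-a)$ with $|a|=1$ to both patterns. The logarithm of the new quotient of radii is
$$
\log\frac{\tilde r}{r^*}-\log\frac{\widetilde{\pw}(a)}{\pw^*(a)}=2\re\big(\bar a(\tilde z-z^*)\big)+O(X_0).
$$
By the maximum principle, $\tilde z-z^*=O(X_0)$ inside the circle as well.

Hence $\tilde z_v=f(z_v)+O(X_0)$. The same follows for black vertices from (\ref{hirota}). Q.E.D.

\medskip

\noindent{\it Proof of Theorem \ref{main}:} Constants are absolute again. The discs of $\tilde P/4$ lie in $B_1$, so (\ref{kappa}) and (\ref{lower}) give $u\le C_0$ in $B_{0.95}$. We may assume that $\e$ is small, since otherwise $f=0$ will do. Put $M=1+C_0-\max_{B_{0.7}}u\ge1$, so that $V\le Ce^{-M}$ in $B_{0.7}$. If $M\ge2\log(1/\e)$, Lemma \ref{lip} shows that a constant $f$ will do.

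Let $M<2\log(1/\e)$. Lemma \ref{harnack}, applied to $u-C_0$, gives $|u|\le CM$ in $B_{0.7}$. For $x\in B_{0.68}$ and $s\le0.02$ let $o(s)$ be the oscillation of $u$ over the vertices in $B(x,s)$. Applying Lemma \ref{harnack} to $u-\min_{B(x,s)}u$, we get
$$
o(3s/4)\le C\max\{1,\,o(s)-o(3s/4)\}
$$
as long as $M\e/s$ is small. Iteration gives $o(s)\le C$ for $s=cM^{-C}$.

Choose points $x_j\in B_{0.68}$ so that the discs $B(x_j,s/8)$ cover $B_{0.68}$ with bounded overlap. Apply Proposition \ref{local}, rescaled, in each $B(x_j,s)$. It gives functions $f_j$ on $B(x_j,s/2)$ with $|f_j''|\le Ce^{-M}/s$, for which the errors in (\ref{mainest}) are at most $X=Ce^{-M}s^{-2}X_0$. By (\ref{interp}), $f_j-f_k=O(X)$ on $B(x_j,s/3)\cap B(x_k,s/3)$.

Glue the $f_j$ with a partition of unity subordinate to the discs $B(x_j,s/4)$. The result $f_0$ is $O(X/s^2)$-close to each $f_j$ in $C^2$, so $\bar\partial f_0$ is $O(X/s^2)$ in $C^1$. Subtract from $f_0$ the Cauchy transform of $\chi\bar\partial f_0$, where $\chi$ is a cut-off in $B_{0.68}$ equal to $1$ on $B_{2/3}$. We obtain a bounded holomorphic $f$ with errors $O(X/s^2)=O(e^{-M}M^CX_0)=O(X_0)$. Q.E.D.

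\section{Discrete Riemann mapping}\label{secRiem}

In this section $\tilde P$ is maximal, so $\kappa=r\le\e$ at the boundary white vertices. We first prove an analog of Koebe's one-quarter theorem. Let $d_P$ be the distance to the boundary of the carrier.

\begin{proposition}\label{koebe}
With an absolute constant, $\kappa_v\le C(d_P(z_v)+\e)$.
\end{proposition}

\begin{lemma}\label{boundary}
If $x$ is a boundary point of the carrier and $8\e\le s\le R/4$, then
$$
\max_{B(x,s)}\kappa\le CR+\frac{Cm}{\sqrt{\log(R/s)}},\qquad m=\max_{B(x,2R)}\kappa .
$$
\end{lemma}
\pf The function $\chi=(\kappa-R)_+$ vanishes at the boundary. By Lemma \ref{sub}, $\Xi=\chi+\pw(x)/(2R)$ satisfies $\Delta_P\Xi\ge0$ at interior vertices. In $B(x,2R)$ we have $\Xi=\chi+O(R)$ and $\nabla\Xi=\nabla\chi+O(1)$. Test this inequality with $(\chi-\zeta)_+$ as in Lemma \ref{energy}, where $\zeta$ now rises from $0$ on $B(x,5R/4)$ to $m$ outside $B(x,7R/4)$. We get $\sum_{B(x,R)}A|\nabla\chi|^2\le C(m+R)^2$. By (\ref{coarea}) there is a generic $t\in(2s,R)$ with
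$$
\var_t\chi\le C(m+R)/\sqrt{\log(R/s)} .
$$
The carrier is a Jordan domain, so $\arg(z-x)$ has a continuous branch on the carrier without $x$. Use its value at $z_v$ to lift each cell $\Pi_v$ near the circle $|z-x|=t$ to the Riemann surface of $\log(z-x)$. Cells that share a chord still share it after lifting, because their kite lies in the carrier. The circle lifts to a line. On this line $\sum\chi_v{\bf 1}_{\Pi_v}$ has compact support and variation at most $\var_t\chi$. Hence $\chi_v\le\var_t\chi$ for every cell meeting the circle.

Now apply the maximum principle to $\Xi$ on the set of interior vertices whose cells lie inside the circle. Any other neighbour of this set is a boundary vertex or has a cell meeting the circle. So $\chi\le\var_t\chi+CR$ on the set. Q.E.D.

\medskip

We also need a local normalization. Let $B(x,R)$ lie in the carrier, with $\e\le cR$. Apply an automorphism to $\tilde P$ so that $\tilde z=0$ at a white vertex close to $x$. By (\ref{kappa}) and (\ref{lower}), $V\le C/R$ in $B(x,R/2)$. By Lemma \ref{lip} there is an absolute constant $c_0$ such that
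\begin{equation}\label{normal}
|\tilde z|\le\frac12,\qquad\frac3{8\kappa}\le V\le\frac1\kappa\qquad\mbox{in }B(x,c_0R).
\end{equation}

\noindent{\it Proof of Proposition \ref{koebe}:} If the statement fails, then for each integer $l$ there is a pattern with
$$
N=\max_v\frac{\kappa_v}{d_P(z_v)+l\e}\ge l .
$$
Apply a similarity so that the maximum is attained at $0$ and $d_P(0)+l\e=1$. Then $\e\le1/l$, $\kappa/N\le2+|z|$, and $\kappa/N=1$ at $0$. Lemma \ref{boundary} with $R=1$ shows that, for $8\e\le s\le1/4$,
\begin{equation}\label{decay}
\frac\kappa N\le\frac Cl+\frac C{\sqrt{\log(1/s)}}\qquad\mbox{at the vertices of }B_5\mbox{ with }d_P<s .
\end{equation}
In particular $d_P(0)\ge c$ for large $l$. Along a subsequence the open carriers converge in the sense of Carath\'eodory to a simply connected domain $U\ni0$ with a boundary point in $\bar B_1$.

Suppose that $\kappa/N$ stays above a positive constant at vertices tending to $x\in U$. Use (\ref{normal}) with $R={\rm dist}(x,\partial U)/2$, normalizing at these vertices. Then $NV$ is bounded below in $B(x,c_0R)$ and bounded above at one vertex. By Lemma \ref{harnack}, $\log(NV)$ is bounded in $B(x,c_0R/2)$. In a smaller disc $\tilde z$ and $\tilde r$ tend to $0$, by Lemma \ref{lip}, so $\log(\kappa/N)=-\log(2NV)+o(1)$. By Proposition \ref{local}, a subsequence of $\log(\kappa/N)$ converges uniformly to a harmonic function in $B(x,c_1R)$, with an absolute constant $c_1$.

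Starting from $x=0$ and using chains of discs, we obtain a harmonic limit in all of $U$. Write it as $\log|\varphi|$, with $\varphi$ holomorphic and $|\varphi(0)|=1$. Every point of $\partial U$ is a limit of boundary points of the carriers. So by (\ref{decay}), $\varphi$ extended by zero is continuous in $B_4$. By Rad\'o's theorem a continuous function that is holomorphic off its zero set is holomorphic. But $B_4\setminus U$ contains a nondegenerate continuum, so $\varphi\equiv0$. This is a contradiction. Q.E.D.

\medskip

\noindent{\it Proof of Theorem \ref{riemann}:} On the carrier $d-\e\le d_P\le d$. Put $\varrho=(1-|\Phi|^2)/(2|\Phi'|)$. By the classical Koebe theorem $d/2\le\varrho\le2d$.

\smallskip

\noindent{\it Local solutions of the Liouville equation.} Take a Whitney family of discs $U_j=B(x_j,c\,d(x_j))$, with $c$ small, such that the $\frac12U_j$ cover $\Omega$ and the $8U_j$ have bounded overlap. Let $\eta_j$ be a partition of unity with $\eta_j$ supported in $U_j$ and with derivatives of order $k$ bounded by $Cd^{-k}$. Let $J$ be the finite set of $j$ for which $x_j$ lies in the carrier and $d(x_j)\ge K\e$, where $K$ is a large absolute constant.

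For $j\in J$, (\ref{lower}) and Proposition \ref{koebe} give $\kappa\asymp d$ in $8U_j$. So $V\asymp1/d$ there in the normalization (\ref{normal}) at $x_j$. Proposition \ref{local} gives a holomorphic $f_j$ on $5U_j$ with $|f_j'|\asymp1/d$. At the vertices of $4U_j$, in this normalization,
\begin{equation}\label{fj}
\tilde z=f_j(z)+O(\mu),\qquad V=|f_j'(z)|(1+O(\mu)),
\end{equation}
because $(\e/d)^2\log(d/\e)\le C\mu$. In particular $|f_j|\le3/4$ on $4U_j$. Put
$$
\varrho_j=\frac{1-|f_j|^2}{2|f_j'|},\qquad\xi_j=\log\frac\varrho{\varrho_j}.
$$
Then, with the ordinary Laplacian $\Delta$,
\begin{equation}\label{liouville}
\varrho^2\Delta\xi_j=e^{2\xi_j}-1,\qquad|\xi_j|\le C,\qquad|\nabla^2\xi_j|\le Cd^{-2}.
\end{equation}
At white vertices $\kappa=\varrho_j(1+O(\mu))$, and $\kappa$ does not depend on the normalization. So (\ref{interp}) gives $\xi_j-\xi_k=O(\mu)$ on $3U_j\cap3U_k$. On $\bigcup_{j\in J}U_j$ define $\xi=\xi_j$, where $j$ is the first index whose disc contains the point.

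\smallskip

\noindent{\it A weighted estimate.} Let $\eta=\sum_{j\in J}\eta_j$. On the set $\{d>2K\e\}$ this function is locally constant, and on the rest of $\Omega$ we have $\mu\ge c$. The weight $Q=(1-|\Phi|^2)^2$ satisfies
$$
\varrho^2\Delta Q=(4|\Phi|^2-2)Q,\qquad Q\varrho^{-2}=4|\Phi'|^2,\qquad|\Delta(\eta_jQ)|\le C|\Phi'|^2 .
$$
Let $\Psi(t)$ be either $\cosh8t-1$ or $|t|$, and put $\Psi^*(t)=\Psi'(t)(e^{2t}-1)$. By convexity and (\ref{liouville}), $\varrho^2\Delta\Psi(\xi_j)\ge\Psi^*(\xi_j)$ in the sense of distributions. Test this with $\eta_jQ\varrho^{-2}$ and sum over $J$. Replace each $\xi_j$ by $\xi$, at a total cost $O({\cal E})$. The terms of $\Delta(\eta Q)$ containing derivatives of $\eta$ also contribute $O({\cal E})$. We obtain
\begin{equation}\label{weighted}
\int\eta\,\Psi^*(\xi)|\Phi'|^2\le\int\eta\,(4|\Phi|^2-2)\Psi(\xi)|\Phi'|^2+C{\cal E}.
\end{equation}
For $\Psi=\cosh8t-1$ we have
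$$
\Psi^*/\Psi\ge\max\{8,2/|t|\}\,(1-e^{-2|t|})\ge8(1-e^{-1/2})>3 .
$$
So (\ref{weighted}) gives $\int\eta\,\xi^2|\Phi'|^2\le C{\cal E}$. For $\Psi=|t|$ we have $\Psi^*\ge2|t|-2t^2$, and (\ref{weighted}) now gives
\begin{equation}\label{L1}
\int\eta\,(1-|\Phi|^2)\,|\xi|\,|\Phi'|^2\le C{\cal E}.
\end{equation}

\smallskip

\noindent{\it Recovery of the map.} Constants may now depend on $\tau$. Only boundedly many discs $U_j$ meet the connected set $\{|\Phi|\le\tau\}$. If $c_\tau$ is small, they belong to $J$, and $\eta=1$ and $\mu\le C{\cal E}$ on $3U_j$. By (\ref{L1}) the mean of $|\xi_j|$ over $3U_j$ is $O({\cal E})$. Equation (\ref{liouville}) can be read as a linear equation for $\xi_j$ with a bounded smooth coefficient. Interior estimates therefore show that $\xi_j=O({\cal E})$ in $C^2(2U_j)$, with lengths measured in units of $d(x_j)$.

Compose $f_j$ and $\Phi$ with automorphisms so that both vanish at $x_j$ and have positive derivative there. Then $Y=(f_j')^{-1/2}$ solves
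$$
Y''=\frac{\partial^2\varrho_j}{\varrho_j}\,Y,\qquad Y(x_j)^2=2\varrho_j(x_j),\qquad\frac{Y'}{Y}(x_j)=\frac{\partial\varrho_j}{\varrho_j}(x_j).
$$
The same holds for $\Phi$ with $\varrho$. Hence the two maps, and the logarithms of their derivatives, differ by $O({\cal E})$ on $U_j$. By (\ref{fj}) and (\ref{mobius}), estimate (\ref{riemest}) holds in $U_j$ for $T_j(\tilde P)$, with some automorphism $T_j$.

If $\frac12U_j$ meets $\frac12U_k$, then $T_jT_k^{-1}$ moves the points $\Phi(z_b)$, $z_b\in U_j\cap U_k$, by $O({\cal E})$. These points lie in a fixed compact subset of $B_1$, and two of them are at distance at least $c$. So $T_jT_k^{-1}$ is $O({\cal E})$-close to the identity. Therefore a single $T_j$ serves for all the discs. Q.E.D.

\section{Concluding remarks}\label{secGen}

\subsection{The order of convergence to the Riemann map}

\noindent{\it Proof of Corollary \ref{rates}:} We have
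$$
{\cal E}(\e)=\frac32\e^{3/2}\int_\e^\infty{\cal A}(t)\,t^{-5/2}dt .
$$
So ${\cal A}(t)=O(t^\gamma)$ implies ${\cal E}(\e)=O(\e^\gamma)$. Koebe's distortion theorem gives $d\ge(1-|\Phi|)^2d(x_0)/16$. Hence ${\cal A}(t)\le C(t/d(x_0))^{1/2}$, which proves the first statement.

For the converse in the second statement, let $\Omega_1$ be the component of $\{d>\e/2\}$ containing $x_0$. It is simply connected. Let $\Phi_1$ be its Riemann map with $\Phi_1(x_0)=0$. Hexagonal packings filling $\Omega_1$ as in \cite{RS}, with radii tending to $0$, are eventually $\e$-fillings of $\Omega$. By Theorem \ref{riemann} for $\Omega_1$, their invariant $2\kappa$ tends to $1/|\Phi_1'(x_0)|$ at vertices tending to $x_0$. The image of $\Phi\circ\Phi_1^{-1}$ has area at most $\pi-{\cal A}(\e/2)$, so
$$
|\Phi'(x_0)/\Phi_1'(x_0)|^2\le1-{\cal A}(\e/2)/\pi .
$$
By (\ref{kappa}), one of the errors in (\ref{riemest}) is then at least $c{\cal A}(\e/2)$, in any normalization.

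For convex and $C^{1,\alpha}$ domains $\Phi'$ is bounded. Near a corner of angle $\beta<2\pi$ it is of order $({\rm distance})^{\pi/\beta-1}$. In each case ${\cal A}(t)\le Ct$. These boundaries are rectifiable, so $(\Phi^{-1})'$ is bounded on a set of radii of positive measure. This gives ${\cal A}(t)\ge ct$. Q.E.D.

\medskip

\noindent{\bf Remark.} The universal exponent is tied to the integral means of conformal maps. Suppose that $\int_0^{2\pi}|(\Phi^{-1})'(re^{it})|^{-1}dt=O((1-r)^{-\beta})$. Then Koebe's theorem and Chebyshev's inequality give ${\cal A}(t)=O(t^{1/(1+\beta)})$. By \cite{HeS} one may take $\beta=0.41$, so the error is $O(\e^{0.7})$ for each fixed domain. The bound $\beta<1/4$ of the recent preprint \cite{O} gives $O(\e^{4/5})$.

\subsection{Sharpness of the main theorem}

Let $P$ come from the regular hexagonal packing by circles of radius $\e$ in $B_2$, and let $\tilde P=T(P)$ with $T(z)=1/(z-4)$. Then $\tilde z_b=T(z_b)$, while $c\e^2\le|\tilde z_v-T(z_v)|\le C\e^2$. Suppose that a holomorphic $f$ with $|f|\le C$ approximates $\tilde z$ with error $X\le\e^2$. By (\ref{interp}) and Cauchy's estimate, $f'-T'=O(\e^2)$ in $B_{1/4}$. Comparing the two ends of an edge gives $2X\ge c\e^2-C\e^3$. So the exponent $2$ in Theorem \ref{main} cannot be increased.

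\subsection{Open questions}

The logarithm in (\ref{mainest}) arises because each dyadic scale contributes $\e^2$ in Lemma \ref{improve}. It is not decided here whether the logarithm is necessary for irregular patterns.

Patterns with branch points are not covered. For them $u$ is only a subsolution and Lemma \ref{harnack} fails. It would be interesting to know whether (\ref{mainest}) remains true.

\end{document}
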